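# Aging without detailed balance in the $p$-spin model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Metropolis and heat-bath dynamics of the Ising $p$-spin model with randomly asymmetric couplings. Detailed balance fails and the invariant measure is unknown. Cugliandolo, Kurchan, Le Doussal and Peliti predicted that such a system still ages, like a trap model, on time scales that diverge with its size $N$. We prove that it does for large fixed $p$ and strong asymmetry. Up to errors that vanish as $p\to\infty$, at age $e^{\gamma N}$ the system lies at depth $\gamma N/\beta$ and its correlation time has exponent $\gamma$. An averaged two-time overlap takes the value prescribed by the arcsine law. For every fixed nonzero asymmetry, we show that the dynamics first decorrelates in bounded time and later freezes, and we find the exponent of its mixing time.

## 1. Introduction

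The accepted picture of activated aging is that of Bouchaud's trap model [7]: a glassy system falls into ever deeper valleys, and the time it needs to leave the current one is comparable with its age. This picture was established for the Random Hopping dynamics of the Random Energy Model (REM) in [4], and for that of the $p$-spin model in [3], [8]. For Metropolis dynamics of the REM, Černý and Wassmer [9] proved convergence of a clock process and Gayrard [15] proved aging. For Glauber dynamics of the $p$-spin model, exponential lower bounds on the mixing time are known; see [17] and its references. All these dynamics are reversible.

In neural networks and ecosystems, however, interactions are not reciprocal. Parisi [19] and Crisanti and Sompolinsky [10] found that, in several mean-field models, any random asymmetry of the couplings destroys glassy behavior at positive temperature. In 1997 Cugliandolo, Kurchan, Le Doussal and Peliti [11] argued that for $p\ge3$ this conclusion depends on taking $N\to\infty$ first. Deep states should survive the asymmetry, and a finite system should eventually find them and age as a trap model does. Their evidence for this last step came from simulations of the Ising model with Metropolis rates. They left open how the times needed to fall into traps and to escape from them scale with $N$.

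Rigorous work on non-reciprocal models has dealt with the limit $N\to\infty$ at fixed times [6], and with counting equilibria [5], [16]. The first limit is also the setting of [2], which treats the model of [14]: two glasses joined by a deterministic antisymmetric coupling. To our knowledge, activated aging has not been proved for a non-reciprocal spin glass. We prove it here for the Ising model of [11] with $p$ large.

### 1.1. Main results

On $\{-1,1\}^N$ let $d$ be the Hamming distance and $R=1-2d/N$ the overlap. Let $J_I$ and $J'_{i,I}$ be independent standard Gaussian variables with law $\mathbb P$, indexed by the $p$-element sets $I\subset[N]$ and by $i\in I$. With $x^I=\prod_{j\in I}x_j$, set
$$H(x)=\sqrt{N/\tbinom Np}\,\sum_I J_Ix^I,\qquad s_i(x)=\sqrt{N/\tbinom Np}\,\sum_{I\ni i}(J_I+\kappa J'_{i,I})\,x^I. \tag{1.1}$$
The energy is $-H$, and we call $\bar H=H/N$ the *depth*. Fix $\beta>0$. The process $X$ flips spin $i$ at rate $\lambda_i(x)=\lambda(s_i(x))$, where
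$$\lambda(s)=\min(1,e^{-2\beta s})\quad\text{or}\quad\lambda(s)=(1+e^{2\beta s})^{-1}. \tag{1.2}$$
For $\kappa=0$ it is reversible with respect to $e^{\beta H}$. In general, the couplings felt by two spins of the same set $I$ have correlation $1/(1+\kappa^2)$, which is the symmetry parameter of [11]. We consider two ranges of asymmetry:
$$\kappa_0\le\kappa\le p^{1/10},\quad\text{with }\kappa_0>0\text{ fixed and arbitrary}, \tag{1.3}$$
$$(\log p)^2\le\kappa\le p^{1/10}. \tag{1.4}$$

We write $P_x$ for the law of $X$ started at $x$, given the couplings, and $P$ when the start is uniform. A statement holds *for large $p$* if there is $p_0$, depending on the other fixed parameters, such that for each $p\ge p_0$ and each admissible $\kappa$ it holds $\mathbb P$-almost surely for all large $N$. *With high probability* (w.h.p.) refers to the law of $X$ as $N\to\infty$, with uniform start unless stated otherwise. Put
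$$\beta_c=\sqrt{2\log2},\qquad a_*=\min(\beta,\beta_c),\qquad F(a)=\beta a-a^2/2.$$

**Theorem 1.1.** *Assume (1.4). Let $0<\gamma_-<\gamma<\gamma_+<\beta a_*$, $\rho\in(0,1)$ and $t=e^{\gamma N}$. For large $p$, w.h.p.,*
$$|\bar H(X_t)-\gamma/\beta|\le\rho,\qquad \min_{0\le s\le e^{\gamma_-N}}R(X_t,X_{t+s})\ge1-\rho,\qquad |R(X_t,X_{t+e^{\gamma_+N}})|\le\rho.$$

To examine two comparable times, let $\xi,\xi'$ be independent exponential variables of mean $e^{\gamma N}$, independent of $X$, and set $\mathcal C_N(\gamma)=E\,R(X_\xi,X_{\xi+\xi'})$.

**Theorem 1.2.** *Assume (1.4). Let $0<\gamma_1<\gamma_2<\beta a_*$ and $\rho\in(0,1)$. For large $p$,*
$$\Big|\int_{\gamma_1}^{\gamma_2}\big[\mathcal C_N(\gamma)-(1-\gamma/\beta^2)\big]\,d\gamma\Big|\le\rho.$$

*Remark.* In the REM on the time scale $e^{\gamma N}$, the correlation between times $t$ and $t+s$ tends to the Beta$(\alpha,1-\alpha)$ distribution function at $t/(t+s)$, with $\alpha=\gamma/\beta^2$ [15]. Since $\xi/(\xi+\xi')$ is uniform, this arcsine law gives the value $1-\alpha$ found in Theorem 1.2.

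The next theorem allows weak asymmetry. Let $t_{\rm mix}$ be the first time at which, from every starting point, the law of $X$ is within $1/4$ of the invariant measure in total variation.

**Theorem 1.3.** *Assume (1.3). Let $\rho\in(0,1)$ and $0<a\le a_*$. There is $T_0=T_0(\kappa_0,\rho)$ such that the following hold for large $p$.*

1. *Given $t\le\exp(N^{1/3})$, w.h.p. $|R(X_t,X_{t+s})|\le\rho$ for all $s\in[T_0,\exp(N^{1/3})]$.*
2. *Let $t\ge e^{\beta aN}$, and let $t'$ be uniform on $[0,t]$ and independent of $X$. For any initial law, including the invariant one, w.h.p. $R(X_{t'},X_{t'+s})\ge1-\rho$ for all $0\le s\le e^{(F(a)-\rho)N}$.*
3. *$|N^{-1}\log t_{\rm mix}-\beta\beta_c|\le\rho$.*

*Remark.* We do not treat small $p$, and we obtain only an average of the arcsine law. Whether Theorems 1.1 and 1.2 hold throughout (1.3) remains open. The stronger assumption (1.4) is used only in Section 6.

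### 1.2. The clock process: falling and escape times

As in [9] and [15], we compare physical time with an auxiliary time that ignores sojourns in deep valleys. Let
$$G=\{x:\bar H(x)\le(\log p)^2/\sqrt p\}.$$
A *move* is a jump of $X$ made from a point of $G$. The *clock process* $S_n$ is the time of the $n$-th move. We write $\tau_A$ for the hitting time of $A$.

In Section 2 we define sets of *traps* $A_a\subset\{\bar H\ge a\}$. Given $0<a<\beta_c$ and $\delta>0$, we formulate four conditions.

**Condition (C0).** We have $\max|\bar H|\le\beta_c+\delta$ and $|A_a|\ge2^Ne^{-(a^2/2+\delta)N}$. Every connected component of $G^c$ has diameter at most $\delta N$.

**Condition (C1).** For all $y\in A_a$, with $t(y)=e^{\beta H(y)-\delta N}$,
$$P_y(\tau_G\le t(y))\le e^{-\delta N/2},\qquad P_y(X_t=y,\ \tau_G>t)\ge e^{-\delta N}\quad\text{for }1\le t\le t(y).$$

**Condition (C2).** For all $x$ and all $y\in A_a$,
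$$P_x(X_T=y)\ge2^{-N}e^{-\beta H(x)_+-\delta N}.$$

**Condition (C3).** For all $x,y$ and $n\ge1$,
$$P_x(\tau_y\le S_n)\le e^{\delta N}\Big[\tbinom N{d(x,y)\wedge\lfloor N/2\rfloor}^{-1}+n2^{-N}\Big].$$

**Theorem 1.4.** *Under (1.3), Conditions (C0)–(C2) hold for large $p$, with $T=T(\beta,\kappa_0,\delta)$. Under (1.4), so does Condition (C3).*

Under (1.4), this answers the question of [11] at exponential order. Falling into a trap of depth $a$ takes about $e^{a^2N/2}$ moves, and escaping takes time about $e^{\beta aN}$.

The spectral gap and stationary hitting time estimates of [9], [15] require reversibility. We replace them by a geometric fact. For each target $y$, the spins that disagree with $y$ flip at the same average rate as the others, unless the process is in an exceptional set. Under (1.4), that set is so sparse that no path can gain much distance by passing through it.

The paper is organized as follows. Section 2 describes the landscape and proves (C0). Section 3 studies the jump chain. Sections 4, 5 and 6 verify (C1), (C2) and (C3), which proves Theorem 1.4. Theorems 1.1–1.3 are proved in Section 7.

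## 2. The landscape: marked points, clusters and traps

From now on (1.3) is assumed; under (1.4) we take $\kappa_0=1$. Constants $C$ do not depend on $N,p,\kappa$. The notation $o_p(1)$ stands for a quantity whose modulus, for large $N$, has a bound that tends to $0$ as $p\to\infty$, uniformly in $\kappa$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $N\to\infty$ at fixed $p$. Ignoring integer parts, we set
$$r=\frac{(\log p)^2}pN,\quad b=10r,\quad \bar\ell=\frac{(\log p)^4}p,\quad\ell=\bar\ell N,\quad w=\frac N{p^{3/2}},\quad L=\frac N{p^{2/5}},$$
and $\sigma=\sqrt{p(1+\kappa^2)}\le2p^{3/5}$. Hamming balls are denoted by $B(x,k)$, and $x^i$ is $x$ with spin $i$ flipped.

Let $\Delta_i(x)=(H(x)-H(x^i))/2$, so that $\sum_i\Delta_i=pH$. Define
$$g_i=\frac{\Delta_i-p\bar H}{\sqrt p},\qquad g_i'=\frac{s_i-\Delta_i}{\kappa\sqrt p},\qquad m=\frac{p\bar H}\sigma.$$
Then
$$\frac{s_i}\sigma=m+\frac{g_i+\kappa g_i'}{\sqrt{1+\kappa^2}}.\tag{2.1}$$
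With $R=R(x,y)$, $v_i=x_iy_i$ and $i\ne j$, (1.1) gives
$$\begin{aligned}\mathbb EH(x)H(y)&=N(R^p+O(1/N)),\\ \mathbb E\Delta_i(x)H(y)=\mathbb E\Delta_i(x)\Delta_i(y)&=pv_i(R^{p-1}+O(1/N)),\\ \mathbb E\Delta_i(x)\Delta_j(y)&=\tfrac{p(p-1)}{N-1}v_iv_j(R^{p-2}+O(1/N)),\end{aligned}\tag{2.2}$$
without error terms if $x=y$. Thus $g(x)$ is distributed as $1-o(1)$ times the projection of a standard Gaussian vector on $(1,\dots,1)^\perp$. The vector $g'(x)$ is standard Gaussian and independent of $H$. By a union bound, almost surely for large $N$,
$$\max_x|\bar H(x)|\le\beta_c+o(1)\le2,\qquad\max_x\big(|g(x)|^2+|g'(x)|^2\big)\le CN.\tag{2.3}$$
For $a,a'>0$, the Gaussian tail bound for $aH(x)+a'H(y)$ gives
$$\mathbb P(\bar H(x)\ge a,\ \bar H(y)\ge a')\le\exp\Big(-\frac{(a^2+a'^2)N}{2(1+|R|^p)}+o(N)\Big).\tag{2.4}$$

**Marked points.** Fix $\varepsilon\in(0,1)$. A set $D\subset[N]$ is *typical at $z$* if the empirical law of $(g_i(z),g'_i(z))_{i\in D}$ is within $\varepsilon$ of the standard Gaussian law on $\mathbb R^2$ in the Wasserstein distance $W_1$.

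Let $D(z,y)=\{i:z_i\ne y_i\}$. Let $\mathcal D(z,y)$ consist of those of the three sets $D(z,y)$, $D(z,y)^c$, $[N]$ that have at least $\ell$ elements. The set of points *marked* for $y$ is
$$M_y=G^c\cup\{z:\text{ some }D\in\mathcal D(z,y)\text{ is not typical at }z\}.$$

**Lemma 2.1.** *Let $f=200/(\varepsilon^2\log p)$. For large $p$, for every $y$, every $k\le p^2$, and all $z_1,\dots,z_k\in M_y$ at mutual distances at least $r$,*
$$kr\le f\Big(N+\sum_{j<k}d(z_j,z_{j+1})\Big).$$

*Proof.* Each $z_j$ is at distance more than $N-r/2$ from at most one of the others. Hence some subsequence of $k'=\lceil k/4\rceil$ points has all its overlaps bounded by $1-r/N$ in modulus, and lies in one of the two sets defining $M_y$.

Fix $y$ and $k'$ points with such overlaps. By (2.2), the cross-covariance of the vectors $(g,g')$ at two of them has norm at most $(p+1)|R|^{p-2}+o(1)\le p^{-3}$. So the joint covariance matrix of these $k'$ vectors has norm at most $2$. The same holds for the $k'$ values of $H/\sqrt N$. In particular, all the points lie in $G^c$ with probability at most $e^{-k'\ell/4}$.

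Next choose one set of $\mathcal D(z,y)$ at each point $z$. The sum of the $k'$ Wasserstein distances has mean $o(1)$, and it is a $\sqrt{k'/\ell}$-Lipschitz function of the joint vector. By Gaussian concentration, it exceeds $k'\varepsilon$ with probability at most $e^{-k'\varepsilon^2\ell/16}$.

Since $\sum_{z'}p^{-d(z,z')}\le e^{N/p}$, there are at most $2^Np^le^{k'N/p}$ sequences of $k'$ points with total length at most $l$. A violation of the lemma with total length $l$ implies $k'\varepsilon^2\ell/20\ge2N+l\log p$. After summing over $y$, its probability is at most
$$4^Np^le^{k'N/p}\cdot2\cdot3^{k'}e^{-k'\varepsilon^2\ell/16}\le(4/e^2)^N.$$
Sum over $k$ and $l$, and apply the Borel–Cantelli lemma. ∎

**Clusters.** A *net* of a set is a maximal subset with mutual distances at least $r$. A *cluster* for $y$ is a connected component $Q$ of $\{z:d(z,M_y)\le b\}$. We write $\bar Q$ for $Q$ together with its neighbors.

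**Corollary 2.2.** *For large $p$ and every $y$:*

1. *Every net of $M_y\cap B(z,2b)$, for any $z$, and every net of $M_y\cap Q$, for any cluster $Q$, has fewer than $p$ points.*
2. *If $Q_1,\dots,Q_j$ are distinct clusters, with $1\le j\le p$ and $\sum_{i<j}d(\bar Q_i,\bar Q_{i+1})\le N$, then $\sum_i\operatorname{diam}\bar Q_i\le92fN$.*

*Proof.* Note that $pr\ge N$ and $f=o_p(1)$. If a net in $B(z,2b)$ had $p$ points, Lemma 2.1 would give $pr\le f(N+40pr)$, which is false.

Let a net of $M_y\cap Q$ have $k(Q)$ points. Every point of $Q$ is within $11r$ of this net. So the net is connected by links of length at most $23r$, and $\operatorname{diam}\bar Q\le23rk(Q)$. A subtree with $k$ points, listed in depth-first order, has length at most $46rk$. Lemma 2.1 again excludes $k=p$.

For the second claim, concatenate the lists of $Q_1,\dots,Q_j$. This gives $k=\sum k(Q_i)\le p^2$ points at mutual distances at least $r$, with total length at most $N+92rk$. Lemma 2.1 yields $kr\le4fN$. ∎

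**Traps.** Fix $y$. As in [17], we condition on $H(y)$. Let $h_i(z)=z_is_i(z)$, and let $\tilde H$ and $\tilde h_i$ be $H$ and $h_i$ minus their conditional means given $H(y)$. These fields are independent of $H(y)$. By (2.2), with $R=R(z,y)$,
$$\begin{aligned}H(z)&=H(y)(R^p+O(1/N))+\tilde H(z),\\ y_ih_i(z)&=p\bar H(y)(R^{p-1}+O(1/N))+y_i\tilde h_i(z).\end{aligned}\tag{2.5}$$
Call $y$ *regular* if $|\tilde H|\le p^{-1/3}N$ on $B(y,\ell)$ and
$$\sum_{i\in U}|\tilde h_i(z_{k_i})|\le p^{19/20}w\tag{2.6}$$
for all of the following choices:

- a path $z_0,\dots,z_L$, with steps of length $0$ or $1$, that starts in $B(y,\ell)$ and stays in $B(z_0,w)$;
- a set $U\subset[N]$ with $|U|\le w$, and indices $k_i\in\{0,\dots,L\}$.

We define $A_a=\{y\text{ regular}:\bar H(y)\ge a\}$.

**Lemma 2.3.** *If $p$ is large enough, there is $c_p>0$ such that $\mathbb P(y\text{ is not regular})\le e^{-c_pN}$ for large $N$.*

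*Proof.* The bound on $\tilde H$ follows from a union bound, since $|B(y,\ell)|\le e^{C\ell\log p}$. We prove (2.6) by chaining.

Consider a sum over $i\in U$ of linear functionals of $h_i$, and let $\phi_i(I)$ be the value of the $i$-th functional on the monomial $z^{I\setminus i}$. Applying Cauchy–Schwarz to the coefficient of each $J_I$, we see that the variance of the sum is at most
$$\sigma^2\sum_{i\in U}\operatorname*{avg}_{I\ni i}\,|I\cap U|\,\phi_i(I)^2.$$
For an evaluation at a point, the average is at most $2$. For a difference of evaluations at $z$ and $z'$, we have $\phi_i(I)^2\le4|(I\setminus i)\cap D(z,z')|$, and the average is at most $12p\,d(z,z')/N$. Passing from $h$ to $\tilde h$ cannot increase variances.

Fix signs and put $Y_j=\sum_{i\in U}\pm\tilde h_i(z_{2^j\lfloor k_i/2^j\rfloor})$. For $2^j\le L$, the variable $Y_j-Y_{j+1}$ has variance at most $12\sigma^2pw\min(2^j,2w)/N$. It is determined by $U$, the signs, the rounded indices, and the path at multiples of $2^j$. There are at most $\exp(CL\log(eN/2^j))$ such choices. For $2^j>L$, the variable $Y_j$ involves only $z_0$. It has variance at most $2\sigma^2w$, and there are at most $e^{C\ell\log p}$ choices.

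A union bound at each level shows that, outside an event of exponentially small probability, every $Y_0$ is at most
$$C\sigma\sqrt{w\ell\log p}+C\sigma\sum_{2^j\le L}\sqrt{\frac{pwL}N\min(2^j,2w)\log\frac{eN}{2^j}}\ \le\ Cp^{9/10}(\log p)^{3/2}\,w.$$
This implies (2.6). ∎

*Proof of Condition (C0).* The bound on $\bar H$ is (2.3). Each component of $G^c$ lies in a cluster, so Corollary 2.2 bounds its diameter.

To count traps we use a second moment, as in [13]. Let $\mathcal I$ be the Cramér rate function of a symmetric sign. It satisfies $\mathcal I(R)\ge R^2/2$ and $\mathcal I(\pm1)=\beta_c^2/2$. Hence, if $p$ is large enough, $a'^2|R|^p/(1+|R|^p)\le\mathcal I(R)$ for all $R$ and all $a'\in(a,(a+\beta_c)/2]$. By (2.4) and the Paley–Zygmund inequality,
$$|\{\bar H\ge a'\}|\ge2^Ne^{-a'^2N/2-o(N)}$$
with probability at least $e^{-o(N)}$.

Each $H(x)$ is $\sqrt N$-Lipschitz in $J$. By Gaussian isoperimetry, the same lower bound therefore holds for $|\{\bar H\ge a\}|$ outside an event of exponentially small probability. By Lemma 2.3, independence and Markov's inequality, almost surely for large $N$ at most $2^Ne^{-(a^2+c_p)N/2}$ of these points are irregular. Choose $a'$ with $a'^2-a^2<\min(\delta,c_p/2)$. ∎

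## 3. Properties of the jump chain

Let $\Phi$ and $\varphi$ be the standard Gaussian distribution function and density. Set
$$m_*=3(1+\kappa_0^{-2}),\qquad\theta=\tfrac12\Phi(-m_*-1),\qquad\mathcal L_y=\{z\notin M_y:m(z)\le m_*+1\}.$$
Write $\lambda_D=\sum_{i\in D}\lambda_i$. Let $q(z,y)=\lambda_{D(z,y)}(z)/\lambda_{[N]}(z)$ be the probability that the jump from $z$ is towards $y$.

**Lemma 3.1.** *Given $\zeta>0$, there is $\varepsilon>0$ such that, for large $p$, all $z\in\mathcal L_y$ and $D\in\mathcal D(z,y)$ satisfy*
$$\lambda_D\ge\theta|D|,\qquad\Big|\frac{\lambda_D}{\lambda_{[N]}}-\frac{|D|}N\Big|\le\zeta\frac{|D|}N,\qquad\Big|q(z,y)-\frac{d(z,y)}N\Big|\le\zeta.\tag{3.1}$$
*If also $m(z)\ge m_*$, then $\sum_{i\in D}\lambda_i\Delta_i\ge\sigma\lambda_D$.*

*Proof.* As $p\to\infty$, $\lambda(\sigma t)\to\mathbf 1_{t<0}$ uniformly outside each neighborhood of $0$. Convergence in $W_1$ implies weak convergence and uniform integrability. So by (2.1), as $\varepsilon\to0$ and $p\to\infty$,
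$$\frac{\lambda_D}{|D|}-\Phi(-m)\to0,\qquad\frac1{|D|}\sum_{i\in D}g_i\lambda_i+\frac{\varphi(m)}{\sqrt{1+\kappa^2}}\to0.$$
These limits are uniform, as one sees along subsequences on which $m\in[-\infty,m_*+1]$ and $\kappa\in[0,\infty]$ converge. This gives the first two bounds in (3.1). The third follows from the second if $d(z,y)\ge\ell$, and from $q\le\bar\ell/\theta$ otherwise.

For $m\ge m_*$, the $\lambda_i$-weighted mean of $\Delta_i/\sigma$ over $D$ is close to
$$m-\frac{\varphi(m)}{(1+\kappa^2)\Phi(-m)}\ \ge\ m-\frac{m+1/m}{1+\kappa^2}\ >\ 2.\qquad∎$$

The last inequality uses $\kappa\ge\kappa_0$. It says that the asymmetry drives the system out of shallow valleys.

A Markov chain $Z$ is *guided for $y$* if at $z$ it picks $D\in\mathcal D(z,y)$, possibly at random, and then flips $i\in D$ with probability $\lambda_i/\lambda_D$. The jump chain of $X$ is guided for every $y$. Let $\hat\tau$ be the exit time of $Z$ from $\mathcal L_y$. Call $z$ *clear for $y$* if $d(z,M_y)\ge2r$ and $m(z)\le m_*+1/2$.

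The next three lemmas hold for large $p$, with $\varepsilon$ as in Lemma 3.1.

**Lemma 3.2.** *Let $Z$ be guided for $y$, with $Z_0=z$, and let $z'\in B(z,3b)$. With probability at least $1-e^{-r}$,*
$$d(Z_k,z')\ge d(z,z')+k-r/2\quad\text{for all }k\le b\wedge\hat\tau.$$
*The same holds for simple random walk, for all $k\le b$.*

**Lemma 3.3.** *A chain guided for $y$ and started at a clear point satisfies $\hat\tau>\exp(N^{2/5})$ w.h.p., uniformly in $y$, the chain and its start.*

**Lemma 3.4.** *For all $x,y$, the $P_x$-probability of visiting a point clear for $y$ by time $1$ is at least $e^{-\beta H(x)_+-o_p(1)N}$.*

*Proof of Lemma 3.2.* By (3.1), each step is towards $z'$ with conditional probability at most $4b/(\theta\ell)=o_p(1)$. The probability of $r/4$ or more such steps is at most $2^b(4b/(\theta\ell))^{r/4}\le e^{-r}$. ∎

*Proof of Lemma 3.3.* It suffices to show that $\hat\tau>b$ and $Z_b$ is clear, except with probability $e^{-c_p\sqrt N}$ for some $c_p>0$.

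Apply Lemma 3.2 to each point of a net of $M_y\cap B(Z_0,2b)$. Except with probability $pe^{-r}$, the chain is unmarked up to and including time $b\wedge\hat\tau$. Moreover $d(Z_b,M_y)\ge2r$ if $\hat\tau\ge b$.

Flipping spin $i$ changes $m$ by $-2p\Delta_i/(\sigma N)$. By (2.3) and (3.1), up to time $b\wedge\hat\tau$ the martingale part of $m(Z_k)$ has increments bounded by $B=O(N^{-1/2})$. Its total conditional variance is at most $V=O(1/N)$. Freedman's inequality [12] bounds the probability that its modulus reaches $u$ by $2\exp(-u^2/(2V+2Bu))$. We take $u=1/8$ and work outside this event.

By Lemma 3.1, the drift of $m$ is at most $-2p/N$ at points of $\mathcal L_y$ with $m\ge m_*$. Let $k\le b\wedge\hat\tau$. If $m(Z_j)<m_*$ for some $j\le k$, the last such $j$ gives $m(Z_k)\le m_*+1/4+o(1)$. Otherwise
$$m_*\le m(Z_k)\le m_*+5/8-2pk/N,$$
which is impossible for $k=b$. Thus $\hat\tau>b$ and $Z_b$ is clear. ∎

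*Proof of Lemma 3.4.* Consider a path $z_0,\dots,z_k$ that flips $i_0,\dots,i_{k-1}$. By (1.2), the probability that $X$ makes exactly these jumps during $[0,t]$ is at least
$$e^{-Nt}\,\frac{(t/2)^k}{k!}\,\exp\Big(-2\beta\sum_{j<k}s_{i_j}(z_j)_+\Big).\tag{3.2}$$

Let $Z$ be simple random walk from $x$. Then
$$H(Z_{k+1})=(1-2p/N)H(Z_k)-2\sqrt p\,g_{i_k}(Z_k).$$
The last term has conditional mean zero and variance at most $Cp$. So for $k\le b$, $H(Z_k)$ differs from $(1-2p/N)^kH(x)$ by $O(\sqrt N)$ in $L^2$. By (2.1), (2.3) and Markov's inequality, with probability at least $3/4$,
$$\sum_{k<b}s_{i_k}(Z_k)_+\le\tfrac12H(x)_++C\sigma b=\tfrac12H(x)_++o_p(1)N.$$
With probability tending to one we also have $m(Z_b)\le1$. Likewise $d(Z_b,M_y)\ge2r$, by Lemma 3.2 applied to a net of $M_y\cap B(x,2b)$. So at least $N^b/2$ paths have all three properties. Sum (3.2) over them, with $t=b/N$. ∎

## 4. Verification of Condition (C1)

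**Lemma 4.1.** *For large $p$, let $y\in A_a$ and $z\in B(y,\ell)$. With $P_z$-probability at least $e^{-o_p(1)N}$, the jumps of $X$ during $[0,\bar\ell]$ form a geodesic from $z$ to $y$.*

*Proof.* By (2.5), a flip towards $y$ has $s_i=-y_ih_i\le|\tilde h_i|$. Cut a geodesic into pieces of length at most $w$ and apply (2.6). The sum in (3.2) is then at most $(\ell+w)p^{19/20}=o_p(1)N$. Now sum (3.2) over the $d(z,y)!$ geodesics. ∎

Choose $K$ and $\eta\in(0,1/3)$ with $2\beta e^{-2K}+4\beta\eta\le\delta/4$. Let $d_*=KN/p$, and call $B(y,d_*+w)$ the *core* of $y$.

**Proposition 4.2.** *For large $p$, all $y\in A_a$ and all $t>0$, the $P_y$-probability of leaving the core by time $t$ is at most $Nt\,e^{-\beta H(y)+\delta N/3}$.*

*Proof.* Construct $X$ from Poisson clocks of rate one whose rings carry independent uniform labels. Spin $i$ flips at a ring of its clock if the label is at most $\lambda_i$.

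Start at $z$ with $d=d(z,y)\in[3w,d_*]$. A *window* lasts until $w$ distinct spins have flipped. Let $d'$ be the distance to $y$ at its end. We claim that
$$E_z\,e^{\Psi(d')-\Psi(d)}\le1,\qquad\text{where }\Psi(d)=(1-2\eta)\beta H(y)(1-e^{-2pd/N}).\tag{4.1}$$
Put $\mu=p\bar H(y)e^{-2pd/N}\in[ae^{-2K}p,\,2p]$. The function $\Psi$ is concave, with $\Psi'(d)=2\beta\mu(1-2\eta)$. By (2.5),
$$y_ih_i(z')\ge\mu-o_p(1)p-|\tilde h_i(z')|\qquad\text{for }z'\in B(z,w).\tag{4.2}$$

We first bound the length of the window. By (2.6) and (4.2), at every point of $B(z,w)$ fewer than $w$ spins have $y_ih_i<0$. During the window, at least $2w$ spins of $D(z,y)$ have not yet flipped. So at least $w$ of them have rate at least $1/2$. The window therefore lasts longer than $t_0=p\log p$ with probability at most $2^we^{-wt_0/4}$.

Up to time $t_0$, the number of repeated flips is dominated by a Poisson variable of mean $wt_0=o_p(1)L$. Call the window *short* if it lasts at most $t_0$ and contains at most $L$ jumps. It fails to be short with probability at most $2e^{-wt_0/5}$. Since $\Psi(d')-\Psi(d)\le4\beta pw$, this event contributes $o(1)$ to (4.1).

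Let $U$ be the set of spins that flip at least once from $y_i$ to $-y_i$ during the window, and let $k=|U|$. Each of the other $w-k$ flipped spins flips exactly once, towards $y$. Hence $d'-d\le2k-w$.

In a short window, apply (2.6) and (4.2) just before the first flip from $y_i$ to $-y_i$ of each $i\in U$. The product of the labels of these $k$ rings is then at most
$$\Pi=\exp(-2\beta\mu k+o_p(1)pw).$$
A uniform label raised to the power $\eta-1$ has mean $1/\eta$. So the expected number of $k$-sets of rings in $[0,t_0]$ whose labels have product at most $\Pi$ is at most
$$\frac{(Nt_0/\eta)^k}{k!}\,\Pi^{1-\eta}\le\exp\big(-2\beta\mu(1-\eta)k+o_p(1)pw\big).$$
Here we used $(Nt_0/\eta)^k/k!\le e^{Cw\log p}$ for $k\le w$. Finally,
$$(1-2\eta)(2k-w)-(1-\eta)k=-\eta k-(1-2\eta)(w-k)\le-\eta w.$$
Short windows thus contribute at most $(w+1)e^{-2\beta\mu\eta w+o_p(1)pw}=o(1)$. This proves (4.1).

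Now start at $y$. On arrival at distance $3w$, begin an *attempt*: run successive windows until one ends at distance less than $3w$ or more than $d_*$. In the first case, wait for the next arrival at distance $3w$ and begin again. The core cannot be left before an attempt ends in the second way. By (4.1) and optional stopping, each attempt does so with conditional probability at most
$$e^{\Psi(3w)-\Psi(d_*)}\le e^{-\beta H(y)+\delta N/3}.$$
The expected number of attempts begun by time $t$ is at most $Nt$. ∎

*Proof of Condition (C1).* By (2.5) and regularity, $\bar H\ge ae^{-2K}/2-p^{-1/3}$ on the core. So the core does not meet $G$, and Proposition 4.2 gives the first bound. For the second, let $X$ stay in the core until time $t-\bar\ell$, and then apply Lemma 4.1. ∎

## 5. Verification of Condition (C2)

Fix a small $\eta>0$, and take $\zeta=\eta^2$ in Lemma 3.1.

**Proposition 5.1.** *For large $p$, if $z$ is clear for $y$, then*
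$$P_z\big(\tau_{B(y,\ell)}\le2/(\eta\theta)\big)\ge2^{-N}e^{-6\eta N}.$$

*Proof.* Consider the following guided chain. At a point $z'$ at distance $d=uN>\ell$ from $y$, it picks $D(z',y)$ with probability
$$\tilde q(d)=\min\{1,\ \max(u,1-u)+\eta\},$$
and it picks the complement otherwise. The complement is picked only when it has more than $\eta N\ge\ell$ elements. The drift towards $y$ is at least $2\eta$. By Azuma's inequality and Lemma 3.3, w.h.p. this chain reaches $B(y,\ell)$ within $N/\eta$ steps without leaving $\mathcal L_y$.

Take such a path, stopped on reaching $B(y,\ell)$. We divide its probability under the jump chain of $X$ by its probability under the guided chain. By (3.1), a step towards $y$ contributes a factor of at least $(1-\eta^2)u/\tilde q(d)$. A step away contributes at least $(1-\eta^2)(1-u)/(1-\tilde q(d))$. The factors $1-\eta^2$ have product at least $e^{-2\eta N}$, and we set them aside.

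Pair each step from $d$ to $d+1$ with the next step from $d+1$ to $d$. With $v=\max(u,1-u)$,
$$(1-\tilde q(d))\,\tilde q(d+1)\le(1-v-\eta)(v+\eta+1/N)\le u(1-u).$$
So each pair contributes at least $1$. At most one step from each level is left unpaired. These steps contribute at least
$$\prod_{d=1}^N\frac{d}{(1+2\eta)\max(d,N-d)}=(1+2\eta)^{-N}\binom{N-1}{\lfloor N/2\rfloor}^{-1}\ge2^{-N}e^{-2\eta N}.$$

Along the path the total jump rate is at least $\theta N$. Given the path, $X$ therefore completes it within time $2/(\eta\theta)$ with probability at least $1/2$. ∎

*Proof of Condition (C2).* Take $\eta\le\delta/20$ and $T=3+2/(\eta\theta)$. Combining Lemma 3.4, Proposition 5.1 and Lemma 4.1, we get
$$P_x(\tau_y\le T-1)\ge2^{-N}e^{-\beta H(x)_+-\delta N/2}.$$
Apply the second bound of (C1), with $\min(\delta,\beta a)/2$ in place of $\delta$, over the remaining time $T-\tau_y$. ∎

## 6. Verification of Condition (C3)

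In this section we assume (1.4). Then $m\le(\log p)^2/\kappa\le1$ on $G$. Hence every point that is not marked for $y$ belongs to $\mathcal L_y$.

Fix $y$ and a small $\eta>0$. Let $d_0=(1/2-\eta)N$. Call $y$ and the points at distance more than $d_0$ from $y$ *absorbing*, and call all other points *live*. Let $v_0(z)$ be the probability that the first absorbing point reached from $z$ is $y$. Define
$$V(z)=\exp\Big(-\sum_{j=1}^{d(z,y)}\psi(j/N)\Big),\qquad\psi(u)=(1-\eta)\log\frac{1-\bar u}{\bar u},$$
where $\bar u$ is the point of $[\eta,1/2-\eta]$ closest to $u$.

**Proposition 6.1.** *For large $p$, $v_0(z)\le e^{o_p(1)N}V(z)$ for all $y$ and $z$.*

*Proof.* For $0\le u\le1/2-\eta$ we have $0<\psi(u)<\log((1-u)/u)$. By strict convexity, $ue^{\psi(u)}+(1-u)e^{-\psi(u)}<1$, and the gap is uniform in $u$. Take $\zeta$ small enough in Lemma 3.1. Then there is $\chi=\chi(\eta)>0$ such that the jump chain satisfies
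$$E_zV(Z_1)\le e^{-\chi}V(z)\qquad\text{for all live }z\notin M_y.\tag{6.1}$$

We have no such estimate on $M_y$, so we let the process leave each cluster at the most favorable point. Call a point *free* if it lies in no cluster. For a cluster $Q$, let $z_Q$ maximize $v_0$ among the points of $\bar Q$ that are free or absorbing. By optional stopping, $v_0\le v_0(z_Q)$ on $Q$.

Define a chain $W$ on the free and absorbing points, constant after absorption. From a live free point, run the jump chain for $b$ steps or until absorption. No marked point is met during these steps. If they end at a live point of a cluster $Q$, *relocate* to $z_Q$. This completes one step of $W$.

The sequence $v_0(W_k)$ is a bounded submartingale. So $v(z)=\lim_kE_zv_0(W_k)$ exists and is harmonic for $W$. It satisfies $v\ge v_0$, with equality at absorbing points.

Run $W$ for $n=\lfloor N/b\rfloor\le p$ steps from a live free point $z$. Let $\mathcal E$ be the event that no two relocations use the same cluster. We first show that
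$$v(z)\le2E_z[v(W_n);\mathcal E].\tag{6.2}$$

Fix a cluster $Q$. A free point is at distance more than $b$ from each point of a net of $M_y\cap Q$. Apply Lemma 3.2 to the net points within distance $3b$; the others stay at distance more than $2b$. Except with probability $pe^{-r}$, after $b$ steps the chain is at distance more than $2b-3r/2>b$ from $M_y\cap Q$. So a given step of $W$ uses $Q$ with conditional probability at most $pe^{-r}$.

If steps $j<k$ use the same cluster, then $W_k=W_j$. Since $v(W_\cdot)$ is a martingale, the contribution of this event to $E_zv(W_n)$ is at most $pe^{-r}E_zv(W_j)=pe^{-r}v(z)$. Summing over $j<k\le n$ proves (6.2).

On $\mathcal E$, Corollary 2.2 bounds the total length of the relocations by $92fN$. Together they therefore multiply $V$ by at most $e^{CfN}$. Let $\Pi$ be the product of the ratios of successive values of $V$ over the true jumps. By (6.1), $\Pi\,e^{\chi\cdot\#\{\text{true jumps}\}}$ has mean at most $1$. If $W_n$ is live, there were $nb\ge N/2$ true jumps. Since $V(y)=1$,
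$$P_z(W_n=y,\ \mathcal E)\le e^{CfN}V(z),\qquad E_z[V(W_n);\ W_n\text{ live},\ \mathcal E]\le e^{CfN-\chi N/2}V(z).$$

Let $\Gamma$ be the maximum of $v/V$ over live free points. By (6.2),
$$\Gamma\le2e^{CfN}(1+\Gamma e^{-\chi N/2}).$$
Since $f=o_p(1)$, this gives $\Gamma\le4e^{CfN}$. For a point $z$ of a cluster $Q$, use $v_0(z)\le v_0(z_Q)$ and $V(z_Q)\le e^{CfN}V(z)$. ∎

*Proof of Condition (C3).* Let $d_1=(1/2-2\eta)N$. Recall that $\log\binom Nd=\sum_{j\le d}\log\frac{N-j+1}j$. If $\eta$ is small enough, Proposition 6.1 therefore gives $v_0(z)\le e^{\delta N/2}\binom N{d(z,y)}^{-1}$ for $d(z,y)\le d_0$. For such $\eta$ we also have $\binom N{d_1}\ge2^Ne^{-\delta N/2}$.

This bounds the probability of hitting $y$ before the distance first exceeds $d_0$ by the first term of (C3). Any later visit to $y$ is preceded by a passage from distance more than $d_0$ to distance $d_1$. By the diameter bound in (C0), each such passage contains a move. So at most $n$ passages are completed by time $S_n$. After each one, $y$ is hit before the distance again exceeds $d_0$ with probability at most $2^{-N}e^{\delta N}$. ∎

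## 7. Proof of Theorems 1.1, 1.2 and 1.3

In this section $\delta$ is chosen small after all other parameters, and $p$ is chosen after $\delta$. We write $A\lesssim B$ if $A\le e^{C\delta N}B$ for large $N$, with $C$ independent of $\delta$. Bounds on $\mathbb P$-expectations are turned into almost sure bounds by Markov's inequality and the Borel–Cantelli lemma.

### 7.1. Arbitrary asymmetry

*Proof of Theorem 1.3.* (1) Take $\zeta=\rho/8$ in Lemma 3.1, and fix a point $y_0$. By the estimates in the proof of Lemma 2.1, a given point fails to be clear for $y_0$ with $\mathbb P$-probability at most
$$4|B(y_0,2r)|\,e^{-\varepsilon^2\ell/16}+\mathbb P(m>1).$$
This is exponentially small, so $X_0$ is clear w.h.p. By Lemma 3.3, w.h.p. $X$ stays in $\mathcal L_{y_0}$ until time $2\exp(N^{1/3})$.

Let $y=X_t$. At each point $z$ visited from time $t$ on, apply Lemma 3.2 to a net of $M_y\cap B(z,2b)$, regarding the jump chain as guided for $y_0$. A union bound shows that w.h.p. the process avoids $M_y$ from the $b$-th jump after $t$ until time $2\exp(N^{1/3})$. It therefore lies in $\mathcal L_y$ during this period.

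By (3.1), the distance $d$ to $y$ then has drift at least $\rho/4$ towards $N/2$ whenever $|d/N-1/2|\ge\rho/4$. Azuma's inequality and a union bound give $|d/N-1/2|\le\rho/2$ from the $(b+4N/\rho)$-th jump on. The jump rate is at least $\theta N$, so $T_0=10/(\rho\theta)$ suffices.

(2) Lowering $a$ and $\rho$ slightly, we may assume $a<\beta_c$. Let $t_a=e^{(\beta a-\delta)N}$. By (C0)–(C2), from any point of $G$ the process has probability $\gtrsim e^{-a^2N/2}$ of avoiding $G$ throughout $[T,T+t_a]$. So the expected time in $G$ during any interval of length $t_a$ is $\lesssim e^{a^2N/2}$.

It follows that the expected time in $G$ during $[0,2t]$ is $\lesssim te^{-F(a)N}$. So is the expected number of moves. If $G$ is visited in $[t',t'+s]$, then either $X_{t'+s}\in G$ or a move occurs in this interval. For $s\le t$, this has probability $\lesssim(1+s)e^{-F(a)N}$. Otherwise $X$ stays in one component of $G^c$, and (C0) applies.

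(3) By (C0) and (C2) with $a$ small, the laws $P_x(X_T\in\cdot)$ have a common component of mass $\gtrsim e^{-\beta\beta_cN}$. Doeblin's argument gives the upper bound.

For the lower bound, take $a$ close to $\beta_c$. By (C0), $A_a$ is too large to lie in one component of $G^c$. By (C1), processes started at traps in two different components w.h.p. stay in these components until time $e^{(\beta a-\delta)N}$. ∎

### 7.2. Regeneration and the clock process

From now on we assume (1.4). Let $\nu$ be the uniform law on $A_{\sqrt\delta}$. By (C0), (C2) and (C3),
$$P_x(X_T\in\cdot)\gtrsim e^{-\beta H(x)_+}\nu,\qquad P(\tau_y\le S_n)+P_\nu(\tau_y\le S_n)\lesssim n2^{-N}.\tag{7.1}$$
In particular, $P_x(X_T\in\cdot)\ge e^{-3\delta N}\nu$ for $x\in G$.

We use the splitting construction of [1], [18]. Wait until $X$ is in $G$, run a *trial* of duration $T$, and repeat. Using independent randomness, declare a trial from $x$ to $x'$ successful with probability $e^{-3\delta N}\nu(x')/P_x(X_T=x')$. Given the past before it starts, a trial succeeds with probability $e^{-3\delta N}$, and its endpoint then has law $\nu$.

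Let $\Theta_1<\Theta_2<\cdots$ be the ends of the successful trials. Their increments are i.i.d. and independent of $\Theta_1$. For a stopping time $\tau$, let $\Theta(\tau)$ be the end of the first successful trial that starts at or after $\tau$.

Moves occur only during trials, at rate at most $N$. Hence, given the past up to $\tau$,
$$[\tau,\Theta(\tau)]\text{ contains at most }e^{4\delta N}\text{ moves, except with probability }e^{-N^2}.\tag{7.2}$$
Also, every successful trial contains a move, since $\nu(G)=0$.

Set $n(a)=\lceil e^{a^2N/2}\rceil$. Call a time $t$ *$a$-restless* if $\bar H(X_t)\le a$ or $X$ visits $G$ during $[t,t+e^{\beta aN}]$. The next four lemmas hold for large $p$.

**Lemma 7.1.** *Let $a,a'\in(0,a_*)$. The expected measure of the set of $a$-restless times before $S_{n(a')}$ is $\lesssim n(a')e^{F(a)N}$.*

*Proof.* Let $n=n(a')$. Since $a'<\beta_c$, (7.1) gives $P_\nu(\tau_y\le S_n)\le1/2$ for all $y$. Let $\Gamma_y$ be the expected time spent at $y$ before $S_n$, starting from $y$. The Markov property at time $T$ gives $\Gamma_y\le T+(1-q)\Gamma_y$ with $q\gtrsim e^{-\beta H(y)_+}$. Hence $\Gamma_y\lesssim e^{\beta H(y)_+}$.

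If $\bar H(y)>a$, let $\Gamma'_y$ count only the restless times spent at $y$. Those before $\tau_G$ have measure at most $e^{\beta aN}$. The same argument at time $\tau_G+T$ gives
$$\Gamma'_y\le e^{\beta aN}+T+(1-e^{-3\delta N}/2)\Gamma'_y.$$
So $\Gamma'_y\lesssim e^{\beta aN}$. By (7.1), the quantity to be bounded is
$$\lesssim n2^{-N}\sum_y\min(e^{\beta H(y)_+},e^{\beta aN})\le ne^{(\beta-a)aN}\,2^{-N}\sum_ye^{aH(y)_+}.$$
Finally, $\mathbb Ee^{aH(y)_+}\le2e^{a^2N/2}$. ∎

**Lemma 7.2.** *Let $0<a<a'<a_*$. W.h.p.,*
$$\tau_{\{\bar H\ge a'\}}>S_{n(a)},\qquad\tau_{A_a}<S_{n(a')},\qquad S_{n(a)}<e^{\beta a'N},\qquad S_{n(a')}>e^{\beta aN}.$$

*Proof.* The first claim follows from (7.1), since $|\{\bar H\ge a'\}|\lesssim2^Ne^{-a'^2N/2}$. Each trial ends in $A_a$ with probability $\gtrsim1/n(a)$. So the expected number of moves before $\tau_{A_a}$ is $\lesssim n(a)$, which gives the second claim.

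Now fix $a''\in(a,a')$. By the first claim, w.h.p. all times before $S_{n(a)}$ are $a''$-restless. Since $a^2/2+F(a'')<\beta a''$, Lemma 7.1 gives the third claim. The fourth follows from the second, applied to $A_{a''}$, and from (C1). ∎

**Lemma 7.3.** *Let $0<a'<a<a_*$. A deterministic time $t=e^{(\beta a+o(1))N}$ is w.h.p. not $a'$-restless.*

*Proof.* Since $F$ is strictly increasing on $[0,\beta]$, we can choose $0<a_-<a<a_+<a_*$ with
$$a_+^2/2+F(a')<\beta a_-.\tag{7.3}$$
Let $\tau=\tau_{A_{a_-}}$ and $y=X_\tau$. Let $\tau+\Xi$ be the time of the last jump from $y$ before the next visit to $G$. No move occurs in $(\tau,\tau+\Xi]$. So Lemma 7.2 gives $\tau+\Xi<t<S_{n(a_+)}$ w.h.p.

Condition on the path up to $\tau$. By the last exit decomposition, $\Xi$ is independent of the shifted path $(X_{\tau+\Xi+u})_{u\ge0}$. Its density at $u$ is proportional to $P_y(X_u=y,\ \tau_G>u)$. By (C1), this density is $\lesssim e^{-\beta a_-N}$.

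Let $\mathcal R$ be the set of $u\ge0$ such that $\tau+\Xi+u$ is $a'$-restless and precedes $S_{n(a_+)}$. This set is conditionally independent of $\Xi$. By Lemma 7.1, w.h.p. its measure is $\lesssim n(a_+)e^{F(a')N}$. So (7.3) gives $P(t-\tau-\Xi\in\mathcal R)\to0$. ∎

**Lemma 7.4.** *Let $0<a_1\le a_2<a_*$ and $\rho\in(0,1)$. Let $\eta>0$ be small enough, and put $n_i=n(a_i+\eta)$. W.h.p. the following hold for all $x,y$ with $\bar H(x)\ge a_1-\eta$, $\bar H(y)\ge a_2-\eta$ and $\tau_x\le S_{n_1}$.*

1. *If $y$ is visited during $[\Theta(\tau_x),S_{n_2}]$, then $|R(x,y)|\le\rho$.*
2. *If $y$ is visited during $[\tau_x,\Theta(\tau_x)]$, then $R(x,y)\ge1-\rho$.*

*Proof.* (1) By (7.1), a given pair is visited in this way with probability $\lesssim n_1n_24^{-N}$. Sum over the deep pairs with $|R|>\rho$, and take the $\mathbb P$-expectation using (2.4). Pairs with $\rho<|R|\le1-\eta$ contribute $\lesssim e^{(C\eta+o_p(1)-\rho^2/2)N}$. For pairs with $|R|>1-\eta$ we use only the depth of $y$. They contribute $\lesssim e^{(C\eta+a_1^2/2-\mathcal I(1-\eta))N}$. Both bounds are exponentially small, because $a_1^2/2<\mathcal I(1)$.

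(2) By (7.1), (7.2) and (C3), the probability for a given pair is
$$\lesssim n_12^{-N}\tbinom N{d(x,y)\wedge\lfloor N/2\rfloor}^{-1}.$$
Sum and take expectations as before. Pairs with $-1/2\le R<1-\rho$ contribute $\lesssim e^{(C\eta+o_p(1)-a_2^2/2)N}$. For pairs with $R<-1/2$ we use only the depth of $x$. They contribute $\lesssim e^{(C\eta-1/8)N}$. ∎

### 7.3. Correlation functions

*Proof of Theorem 1.1.* Let $a_1=\gamma/\beta$, $a_2=\gamma_+/\beta$ and $t_2=t+e^{\gamma_+N}$. Choose $\eta<\rho$ so small that Lemma 7.4 applies, $\beta(a_1-\eta)>\gamma_-$, and $a_1+2\eta<a_2$.

By Lemmas 7.2 and 7.3, w.h.p. $\bar H(X_t)\le a_1+\rho$ and $t$ is not $(a_1-\eta)$-restless. This gives the first assertion. Together with the diameter bound in (C0), it also gives the second.

Likewise, $\bar H(X_{t_2})\ge a_2-\eta$ w.h.p. With $x=X_t$, Lemma 7.2 and (7.2) show that w.h.p. $\tau_x\le t<S_{n_1}$ and
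$$\Theta(\tau_x)\le\Theta(S_{n_1})<t_2<S_{n_2}.$$
Lemma 7.4(1), with $y=X_{t_2}$, gives the third assertion. ∎

*Proof of Theorem 1.2.* It suffices to prove the bound with $C\rho$ in place of $\rho$, for a numerical constant $C$. Let $\mathcal N$ be the event that no $\Theta_k$ lies in $(\xi,\xi+\xi']$. We first show that
$$|\mathcal C_N(\gamma)-P(\mathcal N)|\le\rho+o(1),\qquad\text{uniformly in }\gamma\in[\gamma_1,\gamma_2].\tag{7.4}$$

Fix $a\in[\gamma_1/\beta,\gamma_2/\beta]$, and take $\eta$ from Lemma 7.4 with $a_1=a_2=a$. Choose $\eta'\in(0,\eta/2)$ with
$$(a+2\eta')^2/2+F(a-\eta)<\beta(a-\eta').$$
By compactness, it is enough to treat $|\gamma/\beta-a|<\eta'$.

By Lemma 7.2, $\xi+\xi'<S_{n(a+2\eta')}$ w.h.p. The densities of $\xi$ and $\xi+\xi'$ are at most $e^{-\gamma N}$. So by Lemma 7.1, w.h.p. $\xi>T$ and none of the times $\xi-T$, $\xi$, $\xi+\xi'$ is $(a-\eta)$-restless. In that case $x=X_\xi$ and $y=X_{\xi+\xi'}$ have depth at least $a-\eta$, and no trial is in progress at time $\xi$.

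On $\mathcal N^c$ we then have $\Theta(\tau_x)\le\xi+\xi'$, and Lemma 7.4(1) gives $|R(x,y)|\le\rho$. Applied to the pair $(x,x)$, the same statement forces $\Theta(\tau_x)>\xi$. So on $\mathcal N$ we have $\Theta(\tau_x)>\xi+\xi'$, and Lemma 7.4(2) gives $R(x,y)\ge1-\rho$. This proves (7.4).

Now let $\omega=e^{-\gamma N}$ and $\Lambda(\omega)=1-Ee^{-\omega(\Theta_2-\Theta_1)}$. Then
$$P(\Theta_k\le\xi)=Ee^{-\omega\Theta_1}\,(1-\Lambda(\omega))^{k-1}.$$
By (7.2) and Lemma 7.2, $Ee^{-\omega\Theta_1}\to1$ uniformly for $\gamma\ge\gamma_1$. Each interval between successive $\Theta_k$ contains at least one move, and at most $e^{4\delta N}$ moves except with probability $e^{-N^2}$. So for $\gamma\in\{\gamma_1,\gamma_2\}$, Lemma 7.2 shows that w.h.p. the number of $\Theta_k$ before $\xi$ lies between $\exp(N(\gamma^2/2\beta^2\pm\rho))$. Consequently
$$\Big|\frac1N\log\Lambda(e^{-\gamma_iN})+\frac{\gamma_i^2}{2\beta^2}\Big|\le\rho+o(1),\qquad i=1,2.\tag{7.5}$$

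A direct computation gives $P(\xi+\xi'<\Theta_2-\Theta_1)=\Lambda(\omega)-\omega\Lambda'(\omega)$. Decompose $\mathcal N$ according to the last $\Theta_k$ before $\xi$, and use the lack of memory of $\xi$:
$$P(\mathcal N)=o(1)+\big(\Lambda(\omega)-\omega\Lambda'(\omega)\big)\sum_{k\ge1}P(\Theta_k\le\xi)=1-\frac{\omega\Lambda'(\omega)}{\Lambda(\omega)}+o(1).$$
The right-hand side equals $1+N^{-1}\frac{d}{d\gamma}\log\Lambda(e^{-\gamma N})+o(1)$. Integrate over $[\gamma_1,\gamma_2]$ and use (7.4) and (7.5). Since $\rho$ is arbitrary, the theorem follows. ∎
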